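# Exact Coordination with Fixed-Length Codes and the Uncomputability of Asymptotic Nonnegative Rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the capacity region for exact coordination with fixed-length codes in a two-node network is uncomputable. No algorithm approximates the least communication rate within any given number of bits, at any fixed rate of common randomness, even if the target distribution is rational and has full support. The same holds for strong coordination when the variational distance must vanish with a prescribed exponent. This contrasts with (i) strong coordination without such a requirement, (ii) exact coordination with variable-length codes, and (iii) exact coordination with unlimited common randomness, all of which have single-letter solutions. In matrix terms, we show that the asymptotic nonnegative rank of a positive rational matrix cannot be approximated within any constant factor.

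## I. Introduction

Coordination theory asks how much nodes must communicate for their actions to follow a target joint distribution [1]. For two nodes, strong coordination has a single-letter capacity region [1], [2]. Chou, Bloch, and Kliewer [3] attain this region with explicit polar codes, whose variational distance is bounded by a stretched exponential of the blocklength. One would like to know what it costs to make this error exponentially small, or to remove it, and how to design the corresponding codes.

Exact coordination is now understood for variable-length codes. After work in [4]–[7], Yu [8] obtained a single-letter region for all finite alphabets. For fixed-length codes, which are those of [1]–[3], a formula is known when common randomness is unlimited [9]. Without common randomness, the least number of messages is the nonnegative rank of the target [10], so the optimal rate is the logarithm of its *asymptotic nonnegative rank*. This quantity is studied in [11, Ch. 7] and in [12], which gives a dual description through Strassen's asymptotic spectrum. Its relaxation to vanishing variational distance is governed by Wyner's common information [13]. To our knowledge, neither a formula nor an algorithm has been found for the exact quantity. The known hardness results, for nonnegative rank [14], [15] and for common information [16], concern problems that can be solved in finite time.

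We show that no such formula or algorithm exists. Our contributions are the following.

- We reduce the halting problem to two-node coordination. Given a Turing machine and an integer $\Delta$, we compute a full-support target and integers $R^*$ and $E$. If the machine halts, exact coordination is possible at rate $R^*$ with no common randomness. Otherwise, every code of length $N$ whose communication and common randomness rates sum to at most $R^*+\Delta$ has variational distance larger than $2^{-NE}$.
- We deduce that the exact coordination region and the reliability function of strong coordination are uncomputable. So is a blocklength at which exact codes come within one bit of the optimal rate.
- We deduce that the asymptotic nonnegative rank of matrices cannot be approximated within any constant factor.

The mechanism behind these results is that a matrix with entries $2^{\omega(f,f')}$, where $\omega$ is an alternating form, has rank one on every coset of an isotropic subspace. We design $\omega$ so that its large, nearly isotropic sets encode good strategies for a nonlocal game. We then enlarge the matrix so that covering its diagonal is the only costly part of a nonnegative factorization.

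**Remark 1.** Fixed-length codes that only satisfy the pointwise upper bound $\widetilde p\le(1+o(1))q^{\otimes N}$ have a single-letter optimal rate [6], [8]. Our converse applies as soon as $\frac12q^{\otimes N}\le\widetilde p\le2q^{\otimes N}$. Uncomputability thus comes from having to reproduce atypical actions, which a variable-length code can do with rare long messages.

The only deep result we use is the undecidability theorem of Bowen, Chapman, and Vidick [17], which strengthens $\mathrm{MIP}^*=\mathrm{RE}$ [18]. Three ideas are borrowed. The passage from games to packings of subspaces follows [19], and related gap reductions appear in [20]. The analogy between independent sets and subspaces isotropic for a family of alternating forms is developed in [21]. The four-cycle gadget in Section VI is adapted from Shitov [15]. The main new steps are to merge many alternating forms into one, and to make the gadget work exactly across tensor powers.

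Sections II and III fix notation and recall definitions. Sections IV, V, and VI contain the three stages of the reduction, and the main theorem closes Section VI. Section VII discusses what remains open.

## II. Notation

The set of integers from $a$ to $b$ is $\llbracket a,b\rrbracket$. Logarithms are binary, $H_b$ is the binary entropy function, and $\mathbb V(p,q)\triangleq\sum_x|p(x)-q(x)|$. A distribution on $\mathcal X\times\mathcal Y$ is identified with a matrix, so its i.i.d. extension is a Kronecker power. For matrices, $\le$ is the entrywise order and $\preceq$ is the semidefinite order. We write $\|\cdot\|$ for Euclidean and operator norms.

A subspace of $\mathbb R^n$ is *simple* if it is spanned by vectors with entries in $\{0,\pm1\}$ and disjoint supports. For $\delta\le1/2$, a Hamming ball of radius $\delta N$ among words of a given length at most $N$, over at most $Z$ letters, has at most $2^{NH_b(\delta)}Z^{\delta N}$ elements.

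## III. Review of Coordination, Nonnegative Rank, and Games

### A. Coordination

Fix a target $q=q_{XY}$ on finite alphabets. Node 1 observes $X^{1:N}\sim q_X^{\otimes N}$.

**Definition 1.** A $(2^{NR},2^{NR_0},N)$ code has three parts:

- common randomness $C$, independent of $X^{1:N}$, with at most $2^{NR_0}$ values;
- an encoder at Node 1 that maps $(X^{1:N},C)$ to a message with at most $2^{NR}$ values;
- a decoder at Node 2 that maps the message and $C$ to actions $\widetilde Y^{1:N}$.

Both nodes may use local randomness. The law of $(X^{1:N},\widetilde Y^{1:N})$ is denoted by $\widetilde p$.

**Definition 2.** For $E\in(0,\infty]$, the pair $(R,R_0)$ is *achievable with exponent $E$* if, for all large $N$, some code satisfies $\mathbb V(\widetilde p,q^{\otimes N})\le2^{-NE}$. The case $E=\infty$ is *exact coordination*. The infimum of such $R$ is denoted by $R_E(q,R_0)$.

We recall the following result for comparison only.

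**Theorem 1 ([1], [2]).** If one only requires $\mathbb V(\widetilde p,q^{\otimes N})\to0$, the capacity region is the union of the sets $\{R\ge I(X;V),\ R+R_0\ge I(XY;V)\}$ over Markov chains $X\to V\to Y$ with $|\mathcal V|\le|\mathcal X||\mathcal Y|+1$.

### B. Nonnegative Rank

The nonnegative rank $\operatorname{rank}_+(M)$ is the least number of nonnegative rank-one matrices that sum to $M$. It is computable for rational $M$ [22]. It is submultiplicative, so the asymptotic nonnegative rank

$$\rho_+(M)\triangleq\lim_{N\to\infty}\operatorname{rank}_+(M^{\otimes N})^{1/N}$$

exists and equals the infimum of the sequence.

**Lemma 1 (see [10]).** Every code satisfies $\operatorname{rank}_+(\widetilde p)\le2^{N(R+R_0)}$. Conversely, if $\operatorname{rank}_+(q^{\otimes N})\le2^{NR}$, there is an exact $(2^{NR},1,N)$ code. In particular, $R_\infty(q,0)=\log\rho_+(q)$.

*Proof.* Each value of the message and of $C$ contributes one rank-one term to $\widetilde p$. Conversely, a factorization defines a Markov chain $X^{1:N}\to W\to Y^{1:N}$, where $W$ is the index of the term. Node 1 draws and sends $W$, and Node 2 draws $Y^{1:N}$ given $W$. ∎

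### C. Nonlocal Games

A game has finitely many questions $x$, each with an answer set $\{0,1\}^{\ell(x)}$. It also has a distribution on pairs of questions and a predicate that accepts or rejects each pair of answers to them. Pairs of questions with positive probability are called *contexts*.

A *synchronous strategy* assigns to each $x$ orthogonal projections $(P^x_a)_a$ on some $\mathbb C^n$ that sum to the identity. It answers $(x,y)$ by $(a,b)$ with probability $\tau(P^x_aP^y_b)$, where $\tau\triangleq\frac1n\operatorname{tr}$.

It is a *permutation strategy* if, for each $x$, there are commuting involutive signed permutation matrices $O_{x,1},\dots,O_{x,\ell(x)}$ such that $P^x_a$ projects onto their joint eigenspace with eigenvalues $(-1)^{a_i}$. It *commutes along edges* if $O_{x,i}$ and $O_{y,i'}$ commute whenever $(x,y)$ is a context.

**Theorem 2 ([17, Theorem 1.1]).** There is an algorithm that maps a Turing machine $\mathsf T$ to a game with the following properties. If $\mathsf T$ halts, some permutation strategy that commutes along edges wins with probability $1$. Otherwise, no synchronous strategy wins with probability larger than $1/2$.

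## IV. From Games to Subspace Packings

We first restate Theorem 2 in terms of subspaces attached to the vertices of a graph.

### A. Construction

Take the game of Theorem 2. To avoid an empty graph, add one dummy context, in which a new question with a one-bit answer is repeated and equal answers are accepted. Let $r$ be the number of contexts.

A *vertex* consists of a context and an accepted assignment of answers to its one or two questions. Two vertices are *adjacent* if they assign different answers to some question. In particular, distinct vertices of the same context are adjacent. Number the vertices $1,\dots,v$, and write the edges as $\{j_e,l_e\}$ with $j_e<l_e$, for $e\in\llbracket1,m\rrbracket$. Note that $m\ge1$. Let $\mathsf a$ be the largest size of an answer set, and let $\epsilon\triangleq(1000\,v^4\mathsf a)^{-1}$.

### B. Analysis

**Proposition 1.**

(i) If $\mathsf T$ halts, there are $n_0\ge1$ and simple subspaces $U_1,\dots,U_v\subset\mathbb R^{n_0}$ with $\sum_j\dim U_j=rn_0$. Moreover, for each edge $e$ there are simple subspaces $W_e^+\supset U_{j_e}$ and $W_e^-\supset U_{l_e}$ that are orthogonal complements of each other.

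(ii) If $\mathsf T$ does not halt, then for no $n\ge1$ are there subspaces $U_1,\dots,U_v\subset\mathbb R^n$ such that $\sum_j\dim U_j\ge(r-\epsilon)n$ and

$$|\langle u,u'\rangle|\le\epsilon\|u\|\|u'\|\quad\text{for all }e,\ u\in U_{j_e},\ u'\in U_{l_e}.$$

*Proof.* (i) Take a perfect permutation strategy that commutes along edges, and assign the identity matrix to the dummy question. The matrices of a context commute. Let $U_j$ be their joint eigenspace with the eigenvalues prescribed by vertex $j$. Rejected answers have probability zero, so the dimensions in each context sum to $n_0$.

A joint eigenspace of signed permutations is simple. Indeed, on each orbit of coordinates, an eigenvector is determined by one entry, and all its entries have the same absolute value. Finally, the endpoints of an edge $e$ disagree on some answer bit. Take for $W_e^\pm$ the two eigenspaces of the corresponding matrix, in the appropriate order.

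(ii) Suppose that such subspaces exist. Let the columns of $X_j$ be an orthonormal basis of $U_j$. For a context $p$, let $X_p$ be the concatenation of the $X_j$ over its vertices. Then $\|X_p^{\mathsf T}X_p-I\|\le v\epsilon<1$. Hence, every $X_p$ has at most $n$ columns, and therefore at least $(1-\epsilon)n$.

The matrix $\widetilde X_p\triangleq X_p(X_p^{\mathsf T}X_p)^{-1/2}$ has orthonormal columns, and $\|\widetilde X_p-X_p\|\le v\epsilon$. Let $\widetilde X_j$ be its blocks and $\Pi_j\triangleq\widetilde X_j\widetilde X_j^{\mathsf T}$. Adjacent vertices satisfy $\|\widetilde X_j^{\mathsf T}\widetilde X_l\|\le3v\epsilon$, so that $\tau(\Pi_j\Pi_l)\le9v^2\epsilon^2$.

For a question $x$ in $p$, let $P_a^{p,x}$ be the sum of the $\Pi_j$ over the vertices of $p$ that answer $a$ to $x$. Add the leftover projection $I-\widetilde X_p\widetilde X_p^{\mathsf T}$, whose normalized trace is at most $\epsilon$, to the all-zero answer. These measurements win context $p$ with probability at least $1-\epsilon$. If $x$ also belongs to $p'$, then

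$$\sum_a\tau\big((P_a^{p,x}-P_a^{p',x})^2\big)=2\sum_{a\ne a'}\tau(P_a^{p,x}P_{a'}^{p',x})\le2(9v^4\epsilon^2+2\epsilon)\le5\epsilon.$$

By the Cauchy–Schwarz inequality, replacing $P^{p,x}$ by $P^{p',x}$ changes a winning probability by at most $\sqrt{5\mathsf a\epsilon}<0.08$. Choosing one context for each question therefore gives a synchronous strategy that wins with probability at least $0.84-\epsilon$. This contradicts Theorem 2. ∎

## V. From Subspace Packings to Flat Sets

A packing must satisfy one constraint per edge, whereas a matrix will offer us only one alternating form. We therefore attach to each edge a pair of auxiliary integers with a very large range. A large isotropic set must use half of these auxiliary dimensions, and we make the ranges so different that it must do so edge by edge. The vertex variables enter as additional leading digits, and they inherit a separate constraint from each edge.

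### A. Construction

Define, in this order, the integers

$$s\triangleq\frac{m(m+1)}2,\qquad w\triangleq\frac{22(s+v)}\epsilon,\qquad B\triangleq2^{8v(wv+10s)/\epsilon},$$

$$\kappa\triangleq\frac{2(v+2m)B^m}\epsilon,\qquad\lambda\triangleq\frac{20m^2\kappa^3}\epsilon.$$

Let $\mathcal F$ be the set of tuples $f=(c,h)$, where $c_j\in\llbracket0,2^w-1\rrbracket$ for each vertex $j$ and $h_e\in\llbracket0,B^e-1\rrbracket^2$ for each edge $e$. Set

$$F\triangleq|\mathcal F|=2^{wv}B^{2s},\qquad\chi\triangleq2^{m+v}\,2^{w(v-r)}B^s.$$

We view a word of $\mathcal F^n$ as a real vector $(c,h)$ with blocks $c_j\in\mathbb R^n$ and $h_e\in\mathbb R^n\times\mathbb R^n$. Let $\pi(c)\in\mathbb R^{2mn}$ have $e$-th block $(c_{j_e},c_{l_e})$. Let $J$ be the orthogonal map of $\mathbb R^{2mn}$ that acts on each block by $(a,b)\mapsto(-b,a)$. Define

$$\phi(c,h)\triangleq h+\lambda\pi(c),\qquad\omega(f,f')\triangleq\langle J\phi(f),\phi(f')\rangle.$$

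The form $\omega$ is alternating, integer-valued on words, and additive over the $n$ positions. Let

$$\Omega(f,f',f'')\triangleq\omega(f,f')+\omega(f',f'')+\omega(f'',f)=\omega(f'-f,f''-f).$$

**Definition 3.** A set is *$\theta$-flat* if $|\Omega|\le\theta$ on all triples of its elements. It is *flat* if it is $0$-flat.

### B. Analysis

**Lemma 2.** If $\mathsf T$ halts, there is $n_0$ such that every $\mathcal F^n$ can be partitioned into at most $F^{n_0}\chi^n$ flat sets.

*Proof.* First let $n=n_0$ be as in Proposition 1(i). Consider the subspace of all $(c,h)$ with $c_j\in U_j$ and $h_e\in W_e^+\times W_e^-$. On it, the $e$-th block of $\phi$ lies in $W_e^+\times W_e^-$. Hence, $\omega$ vanishes on this subspace, and its cosets are flat.

A simple subspace $U\subset\mathbb R^D$ has at most $(2A)^{D-\dim U}$ cosets that meet $\llbracket0,A-1\rrbracket^D$. To see this, choose a pivot coordinate in each support. A coset is determined by the coordinates outside the supports, and by the sum or difference of each remaining coordinate with its pivot. The number of cosets that meet $\mathcal F^{n_0}$ is therefore at most

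$$(2^{w+1})^{(v-r)n_0}\prod_{e=1}^m(2B^e)^{n_0}\le\chi^{n_0}.$$

Products of flat sets are flat. For general $n$, use this partition on groups of $n_0$ positions and singletons on the remaining positions. The bound follows because $v\ge r$, and thus $\chi\ge1$. ∎

The converse relies on Lemmas 6–8 of the Appendix.

**Lemma 3.** If $\mathsf T$ does not halt, every $\theta$-flat set $\mathcal A\subset\mathcal F^n$ satisfies $|\mathcal A|\le2^{\lambda\theta}(F/4\chi)^n$.

*Proof.* The case $n=0$ is trivial. Suppose that the bound fails for some $n\ge1$. Lemma 6 gives distributions $Q_1,Q_2,Q_3$ on $\mathcal A$, with covariance matrices $\Sigma_i$, such that

$$H(Q_i)\ge n\log\frac F{4\chi}=n(s\log B+wr-m-v-2)\ge sn\log B,\tag{1}$$

$$|\omega(\Sigma_i^{1/2}\xi,\Sigma_k^{1/2}\xi')|\le\frac2\lambda\|\xi\|\|\xi'\|\qquad(i\ne k).\tag{2}$$

We write $H_i$ for entropies under $Q_i$. We will build a packing that contradicts Proposition 1(ii).

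*Step 1: one subspace per digit.* Write each entry of $h_e$ with exactly $e$ digits in base $B$. For $t\in\llbracket1,m\rrbracket$, let $d^t$ be the vector of the $t$-th leading digits of the entries of $h_{\ge t}\triangleq(h_t,\dots,h_m)$. Let $\mathcal H_t\subset\mathbb R^{2mn}$ be the space of vectors supported on blocks $t,\dots,m$, and let $D_t$ be its dimension. Note that $\sum_tD_t=2sn$.

The variable $S_t\triangleq(c,d^1,\dots,d^{t-1})$ determines every coordinate outside $h_{\ge t}$. Apply Lemma 7 under $Q_i$, with side information $S_t$ and the coordinates $h_{\ge t}$. It gives a subspace $V_i^t\subset\mathcal H_t$ such that

$$\text{each }u\in V_i^t\text{ satisfies }(0,u)=\Sigma_i^{1/2}\xi\text{ for some }\|\xi\|\le\|u\|.\tag{3}$$

Moreover, $h_{\ge t}$ is at root mean square distance at most $\sqrt{D_t}$ from a translate of $V_i^t$ that depends only on $S_t$.

Let $\Lambda$ be the contraction that divides block $e\ge t$ by $B^{e-t}$. Then $d^t$ differs from $\Lambda h_{\ge t}$ by a function of $S_t$ and a vector with entries in $[0,1)$. Hence, $d^t$ is at root mean square distance at most $2\sqrt{D_t}$ from a translate of $\Lambda V_i^t$ that depends only on $S_t$. With $k_i\triangleq\sum_t\dim V_i^t$, the chain rule and Lemma 8 give

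$$H_i(h|c)=\sum_tH_i(d^t|S_t)\le k_i\log B+10sn.\tag{4}$$

*Step 2: two of the distributions nearly fill each $\mathcal H_t$.* Set $\eta\triangleq2\kappa/\lambda\le1/2$. By (2) and (3), for $i\ne k$,

$$|\langle Ju,u'\rangle|\le\eta\|u\|\|u'\|\qquad(u\in V_i^t,\ u'\in V_k^t).\tag{5}$$

The subspaces $JV_i^t$ and $V_k^t$ of $\mathcal H_t$ thus intersect trivially, and $k_i+k_k\le2sn$. After relabeling, we may assume that $k_3\le sn$. Then (1) and (4) give

$$H_3(c)\ge n(wr-m-v-2-10s).\tag{6}$$

For $i\in\{1,2\}$, combining (1), (4), and $H_i(c)\le wvn$ gives $k_i\ge sn-(wv+10s)n/\log B$. Consequently,

$$\sum_t\big(D_t-\dim(JV_1^t+V_2^t)\big)=2sn-k_1-k_2\le\frac{\epsilon n}{4v}.\tag{7}$$

*Step 3: the third distribution is isotropic for every edge.* Write $\Sigma_3^{1/2}\xi=(c(\xi),h(\xi))$, and let $p_t(\xi)$ be the projection of $\pi(c(\xi))$ onto $\mathcal H_t$. Let $\Xi$ be the subspace of all $\xi$ such that

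- $\xi$ is spanned by eigenvectors of $\Sigma_3$ with eigenvalue at most $\kappa^2$;
- $p_t(\xi)\in JV_1^t+V_2^t$ for all $t$.

Since $\operatorname{tr}\Sigma_3\le(v+2m)nB^{2m}$, the first condition has codimension at most $\epsilon n/(4v)$. By (7), so does the second. Hence, $\Xi$ has codimension at most $\epsilon n/(2v)$.

Let $\xi,\xi'\in\Xi$ have norm at most $1$, and write $p\triangleq p_t(\xi)$ and $p'\triangleq p_t(\xi')$. Then $\|h(\xi)\|\le\kappa$ and $\|p\|,\|p'\|\le m\kappa$. For $u\in V_1^t\cup V_2^t$, (2) and (3) give

$$|\langle Ju,h(\xi)+\lambda\pi(c(\xi))\rangle|\le\frac2\lambda\|u\|.$$

Since $Ju\in\mathcal H_t$, it follows that

$$|\langle Ju,p\rangle|\le\eta\|u\|,\quad\text{and likewise}\quad|\langle Ju,p'\rangle|\le\eta\|u\|.\tag{8}$$

Write $p=Ju_1+u_2$ with $u_i\in V_i^t$. By (5), $\|u_2\|\le2\|p\|\le2m\kappa$. By (5) and (8),

$$\|u_1\|^2=\langle Ju_1,p\rangle-\langle Ju_1,u_2\rangle\le\eta\|u_1\|(1+2m\kappa),$$

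so that $\|u_1\|\le3m\kappa\eta$. Using (8) again,

$$|\langle Jp,p'\rangle|\le\|u_1\|\|p'\|+|\langle Ju_2,p'\rangle|\le5m^2\kappa^2\eta=\frac\epsilon2.$$

This holds for all $t\le m$, and trivially for $t=m+1$ with $p=p'=0$. Subtracting the cases $t=e$ and $t=e+1$ isolates edge $e$:

$$|\langle c_{j_e}(\xi),c_{l_e}(\xi')\rangle-\langle c_{l_e}(\xi),c_{j_e}(\xi')\rangle|\le\epsilon.\tag{9}$$

*Step 4: the packing.* Apply Lemma 7 under $Q_3$, with side information $(c_1,\dots,c_{j-1})$ and the coordinates $c_j$. It gives a subspace $U_j\subset\mathbb R^n$ and a linear contraction $\xi_j$ on $U_j$ such that

$$c_j(\xi_j(u))=u,\qquad c_i(\xi_j(u))=0\quad(i<j).$$

The chain rule and Lemma 8 give $H_3(c)\le w\sum_j\dim U_j+5vn$. By (6) and the choice of $w$, we obtain $\sum_j\dim U_j\ge(r-\epsilon/2)n$.

Let $U_j'\triangleq\{u\in U_j:\xi_j(u)\in\Xi\}$. Each $U_j'$ loses at most $\epsilon n/(2v)$ dimensions, so $\sum_j\dim U_j'\ge(r-\epsilon)n$. Take unit vectors $u\in U'_{j_e}$ and $u'\in U'_{l_e}$, and apply (9) to $\xi=\xi_{j_e}(u)$ and $\xi'=\xi_{l_e}(u')$. Because $j_e<l_e$, we have $c_{j_e}(\xi')=0$, so that $|\langle u,u'\rangle|\le\epsilon$. This contradicts Proposition 1(ii). ∎

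## VI. From Flat Sets to Coordination

We now build a matrix whose diagonal can only be covered by nearly flat sets. Covering the diagonal leaves an irregular remainder, which could have a large nonnegative rank. We therefore attach to each off-diagonal entry a gadget of four rows. These rows must be paid for in any factorization, and they absorb the remainder at no further cost.

### A. Target Distribution

Let $\Gamma$ be the set of triples $(f,f',t)$ with $f\ne f'$ in $\mathcal F$ and $t\in\llbracket1,4\rrbracket$. Set $g\triangleq|\Gamma|$, $\mathcal Z\triangleq\mathcal F\cup\Gamma$, and $Z\triangleq F+g$. Choose an integer $1/\delta\ge2$ so large that

$$\varrho\triangleq2^{\delta+H_b(\delta)}Z^\delta<1+\frac\chi{g+3\chi}.\tag{10}$$

Let $\mu\triangleq4^{1/\delta}$, and choose an integer $L\ge3\lambda\log(8Z\mu)/\delta$. For letters or words, set $K(f,f')\triangleq2^{L\omega(f,f')}$. This function is multiplicative over positions, and $K(f,f)=1$.

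Let $(\mathbf e_z)$ be the standard basis of $\mathbb R^{\mathcal Z}$. Define a $\mathcal Z\times\mathcal Z$ matrix $M$ by its rows

$$M_{(f,f',t)}\triangleq\mathbf e_{(f,f',t)}+\mathbf e_{(f,f',t+1)}+\mathbb 1\{t=1\}\,\mathbf e_{f'},$$

$$M_f\triangleq\mathbf e_f+\mu\sum_{f'\ne f}\sum_{t=1}^4K(f,f')\,M_{(f,f',t)},\tag{11}$$

where $t+1$ is read cyclically. The following properties are checked directly.

- **(P1)** The diagonal entries are $1$, and $M(f,f')=\mu K(f,f')$ for $f\ne f'$ in $\mathcal F$.
- **(P2)** If $z\ne z'$ are not both in $\mathcal F$, then $M(z,z')M(z',z)=0$.
- **(P3)** For $f\ne f'$, we have $\mathbf e_{f'}=\sum_{t=1}^4(-1)^{t+1}M_{(f,f',t)}$.

For (P2), note that row $(f,f',t)$ can be nonzero in $\mathcal F$ only at $f'$, whereas column $(f,f',t)$ is nonzero in $\mathcal F$ only at $f$.

Finally, we remove the zeros. Let $G$ be twice the largest entry of $M$, and let $\gamma\triangleq(4ZG)^{-2/\delta}$. Define

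$$M'\triangleq M(I+\nu\mathbf 1\mathbf 1^{\mathsf T}),$$

with a rational $\nu>0$ so small that the entries of $M'-M$ are at most $\gamma$ and at most the smallest positive entry of $M$. Then $M'$ is rational and strictly positive, with entries at most $G$. Moreover, $M'\le2M$ on the support of $M$, and $M'\le\gamma$ elsewhere.

### B. Coding Scheme

By Lemma 1, an exact code amounts to a list of nonnegative vectors, called *generators*, of which every row of the target is a nonnegative combination.

**Lemma 4.** If $\mathsf T$ halts, then $\operatorname{rank}_+(M'^{\otimes N})\le F^{n_0}(g+2\chi)^N$ for all $N\ge1$.

*Proof.* Right multiplication by a nonnegative matrix cannot increase the nonnegative rank, so it suffices to treat $M^{\otimes N}$.

For $n\le N$, take the partition of $\mathcal F^n$ from Lemma 2. Refine it by a greedy coloring, so that distinct words in a block differ in more than $\delta N$ positions. The result has at most $\varrho^NF^{n_0}\chi^n$ blocks, all flat.

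Fix a word $f^{\mathcal B}$ in each block $\mathcal B$. Flatness gives $K(f,f')=K(f,f^{\mathcal B})K(f^{\mathcal B},f')$ for $f,f'\in\mathcal B$. Hence, the vectors

$$\mathbf u_f\triangleq\sum_{f'\in\mathcal B}K(f,f')\bigotimes_i\mathbf e_{f'_i},\qquad f\in\mathcal B,$$

are positive multiples of a single vector $\mathbf u_{\mathcal B}$.

A generator is obtained by choosing a set of $n$ positions, placing some $\mathbf u_{\mathcal B}$ on them, and placing a row $M_z$ with $z\in\Gamma$ on every other position. By (10), the number of generators is at most

$$\sum_{n=0}^N\binom Nn g^{N-n}\varrho^NF^{n_0}\chi^n=F^{n_0}\varrho^N(g+\chi)^N\le F^{n_0}(g+2\chi)^N.$$

Consider a row $\bigotimes_iM_{z_i}$. The factors with $z_i\in\Gamma$ are carried along unchanged. At the other positions, write $z_i=f_i$. A *term* $\sigma$ assigns to each of these positions either a star or a triple $(f_i,f',t)\in\Gamma$. Let $|\sigma|$ be the number of triples assigned. Let $\mathbf x_\sigma$ be the tensor product with factor $\mathbf e_{f_i}$ at a star and factor $K(f_i,f')M_{(f_i,f',t)}$ at a triple. By (11), the row equals $\sum_\sigma\mu^{|\sigma|}\mathbf x_\sigma$.

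Let $\widehat{\mathbf x}_\sigma$ be obtained from $\mathbf x_\sigma$ by replacing the factors at the starred positions $\mathcal S$ with $\mathbf u_{f_{\mathcal S}}$, where $f_{\mathcal S}\triangleq(f_i)_{i\in\mathcal S}$. This is a positive multiple of a generator.

The summand $f'=f_{\mathcal S}$ of $\mathbf u_{f_{\mathcal S}}$ reproduces $\mathbf x_\sigma$. In every other summand, apply (P3) at each position where $f'_i\ne f_i$. We obtain

$$\widehat{\mathbf x}_\sigma=\mathbf x_\sigma+\sum_{\sigma'}\vartheta(\sigma,\sigma')\,\mathbf x_{\sigma'},\qquad\vartheta(\sigma,\sigma')\in\{0,\pm1\},$$

where $\vartheta(\sigma,\sigma')\ne0$ only if $\sigma'$ arises from $\sigma$ by replacing more than $\delta N$ stars with triples. No $\sigma'$ occurs twice, because it determines $f'$.

Define, by increasing $|\sigma'|$,

$$\alpha_{\sigma'}\triangleq1-\sum_\sigma\vartheta(\sigma,\sigma')\,\mu^{|\sigma|-|\sigma'|}\,\alpha_\sigma.$$

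Collecting the coefficients of each $\mathbf x_{\sigma'}$ shows that

$$\sum_\sigma\alpha_\sigma\mu^{|\sigma|}\,\widehat{\mathbf x}_\sigma=\sum_\sigma\mu^{|\sigma|}\,\mathbf x_\sigma.$$

For a given $\sigma'$, at most $2^N$ terms $\sigma$ contribute to the recursion. By induction, $|\alpha_{\sigma'}-1|\le2\cdot2^N\mu^{-\delta N}=2^{1-N}\le1$. All coefficients are therefore nonnegative. ∎

### C. Converse

**Lemma 5.** Suppose that $\mathsf T$ does not halt. If $N\ge1$ and $\frac12M'^{\otimes N}\le P\le2M'^{\otimes N}$, then $\operatorname{rank}_+(P)\ge(g+3\chi)^N$.

*Proof.* Write $P=\sum_{i=1}^ka_ib_i^{\mathsf T}$ with nonnegative vectors and $k=\operatorname{rank}_+(P)\le Z^N$. Since $P(z,z)\ge1/2$, each word $z\in\mathcal Z^N$ has an index $i$ with

$$a_i(z)b_i(z)\ge(2Z)^{-N}.$$

Color $z$ with one such index. The *pattern* of $z$ is obtained by replacing all its letters in $\mathcal F$ with stars.

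Suppose that $z$ and $z'$ have color $i$ and that their patterns differ in $d$ positions. By (P2),

$$(2Z)^{-2N}\le a_i(z)b_i(z')\,a_i(z')b_i(z)\le P(z,z')P(z',z)\le4G^{2N}\gamma^d.$$

Thus $\gamma^d\ge(4ZG)^{-2N}$, which means that $d\le\delta N$. Splitting the color classes by pattern therefore produces at most $k\,2^{NH_b(\delta)}Z^{\delta N}$ classes.

A class whose pattern has $n$ stars is identified with a set $\mathcal A\subset\mathcal F^n$. Let $z,z',z''$ belong to it and correspond to $f,f',f''$. By (P1), $M'^{\otimes N}(z,z')\le(2\mu)^NK(f,f')$. Multiplying around the triangle gives

$$(2Z)^{-3N}\le P(z,z')P(z',z'')P(z'',z)\le8(2\mu)^{3N}\,2^{L\Omega(f,f',f'')}.$$

Hence, $\Omega(f,f',f'')\ge-3N\log(8Z\mu)/L\ge-\delta N/\lambda$. Reversing the triangle changes the sign of $\Omega$, so $\mathcal A$ is $(\delta N/\lambda)$-flat. By Lemma 3, $|\mathcal A|\le2^{\delta N}(F/4\chi)^n$.

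Every pattern with $n$ stars thus needs at least $2^{-\delta N}(4\chi)^n$ classes. Summing over patterns,

$$k\,2^{NH_b(\delta)}Z^{\delta N}\ge2^{-\delta N}\sum_{n=0}^N\binom Nng^{N-n}(4\chi)^n=2^{-\delta N}(g+4\chi)^N.$$

By (10), $k\ge((g+4\chi)/\varrho)^N\ge(g+3\chi)^N$. ∎

Lemmas 4 and 5 yield the main result.

**Theorem 3.** There is an algorithm that maps a Turing machine $\mathsf T$ and an integer $\Delta\ge1$ to a strictly positive rational distribution $q=q_{XY}$ and integers $R^*$ and $E$ with the following properties.

(i) If $\mathsf T$ halts, then $\operatorname{rank}_+(q^{\otimes N})\le2^{NR^*}$ for all large $N$. In particular, $(R^*,0)$ is achievable for exact coordination.

(ii) If $\mathsf T$ does not halt, then for every $N\ge1$, every matrix $P$ with $\frac12q^{\otimes N}\le P\le2q^{\otimes N}$ has $\operatorname{rank}_+(P)>2^{N(R^*+\Delta)}$. In particular, every code with $R+R_0\le R^*+\Delta$ satisfies $\mathbb V(\widetilde p,q^{\otimes N})>2^{-NE}$.

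*Proof.* All the parameters above are computable from $\mathsf T$. The integer $n_0$ is not needed to construct $M'$. Find positive integers $u$ and $R^*$ such that

$$(g+2\chi)^u<2^{R^*}\quad\text{and}\quad2^{R^*+\Delta}<(g+3\chi)^u.$$

Let $q$ be $M'^{\otimes u}$ normalized to sum to $1$. The statements on ranks follow from Lemmas 4 and 5 at blocklength $uN$.

Choose $E$ with $2^{-E}\le\frac12\min_{x,y}q(x,y)$. Then $\mathbb V(\widetilde p,q^{\otimes N})\le2^{-NE}$ implies $\frac12q^{\otimes N}\le\widetilde p\le2q^{\otimes N}$. The statements on codes follow from Lemma 1. ∎

**Corollary 1.** Fix $R_0\ge0$ and $D>0$. No algorithm performs any of the following tasks for all strictly positive rational distributions $q$:

(a) approximate $R_\infty(q,R_0)$ within $D$ bits;

(b) given also an integer $E\ge1$, approximate $R_E(q,R_0)$ within $D$ bits;

(c) approximate the asymptotic nonnegative rank $\rho_+(q)$ within a factor $2^D$;

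(d) output a blocklength at which some exact code without common randomness has rate at most $R_\infty(q,0)+D$.

*Proof.* Apply Theorem 3 with $\Delta>R_0+2D+1$. The rates in (a) and (b) are at most $R^*$ if $\mathsf T$ halts, and at least $R^*+\Delta-R_0$ otherwise. Either approximation would decide the halting problem. Task (c) is task (a) with $R_0=0$. A solution to (d) would solve (c), because $\operatorname{rank}_+(q^{\otimes N})$ is computable for each $N$. ∎

**Remark 2.** A region such as that of Theorem 1 is a finite-dimensional optimization and can be evaluated to any precision. Corollary 1 rules out every characterization with this property, whether single-letter or finite-letter. Furthermore, the computable numbers $\operatorname{rank}_+(q^{\otimes N})^{1/N}$ converge to $\rho_+(q)$ from above. Hence, no effectively enumerable family of converse bounds is tight for all $q$.

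## VII. Concluding Remarks

In the two-node network, a vanishing error can be reached at the optimal rates by explicit low-complexity codes [3]. We have shown that once the error must be zero, or must decay with a prescribed exponent, the optimal rates of fixed-length codes cannot even be estimated. The obstruction does not come from zeros in the target, since all its entries are positive.

Our targets have very large alphabets, and both these alphabets and the exponent $E$ depend on the Turing machine. We have not shown that the problem is uncomputable for a fixed alphabet size or for small exponents. Nor have we exhibited a single rational matrix whose asymptotic nonnegative rank is an uncomputable number. These questions remain open.

## Appendix: Relations Between Entropy and Covariance

Lemma 6 turns approximate flatness into a bound on covariances. Lemma 7 extracts directions in which a random vector still varies after conditioning. Lemma 8 bounds entropy by the number of such directions.

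**Lemma 6.** Let $\omega$ be an alternating form on $\mathbb R^D$, let $\mathcal A\subset\mathbb R^D$ be finite, nonempty, and $\theta$-flat, and let $\lambda>0$. There are distributions $Q_1,Q_2,Q_3$ on $\mathcal A$ with $H(Q_i)\ge\log|\mathcal A|-\lambda\theta$ whose covariance matrices satisfy (2).

*Proof.* Let $(Q_1,Q_2,Q_3)$ maximize

$$\Phi\triangleq\sum_{i=1}^3H(Q_i)+\lambda\,\mathbb E[\Omega(X_1,X_2,X_3)],$$

where the $X_i\sim Q_i$ are independent. The expectation equals $\Omega$ evaluated at the three means. Three uniform distributions therefore give $\Phi=3\log|\mathcal A|$. At the maximum, $\sum_iH(Q_i)\ge3\log|\mathcal A|-\lambda\theta$. Since each entropy is at most $\log|\mathcal A|$, the first claim follows.

Take $i\ne k$ and unit vectors $\xi,\xi'$. Define $\psi(x)\triangleq\langle\xi,\Sigma_i^{-1/2}(x-\mathbb EX_i)\rangle$, using the pseudoinverse. Then

$$\mathbb E[\psi(X_i)]=0,\qquad\mathbb E[\psi(X_i)^2]\le1,\qquad\mathbb E[\psi(X_i)X_i]=\Sigma_i^{1/2}\xi.$$

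Define $\psi'$ from $\xi'$ and $Q_k$ in the same way. Replace $Q_i$ by $(1+\varepsilon\psi)Q_i$ and $Q_k$ by $(1\pm\varepsilon\psi')Q_k$. These are distributions for small $\varepsilon$ of either sign, so the coefficient of $\varepsilon^2$ in $\Phi$ is nonpositive. With the appropriate choice of $\pm$, this reads

$$\lambda\,|\omega(\Sigma_i^{1/2}\xi,\Sigma_k^{1/2}\xi')|\le\frac{\mathbb E[\psi(X_i)^2]+\mathbb E[\psi'(X_k)^2]}{2\ln2}\le2.\qquad∎$$

**Lemma 7.** Let $X\in\mathbb R^D$ be a finitely supported random vector with covariance $\Sigma$, and let $S$ be a function of $X$. Let $P$ be the projection onto a set of $D'$ coordinates. There are a subspace $U$ of the range of $P$ and a linear contraction $\xi:U\to\mathbb R^D$ such that

(a) $\mathbb E\big[\operatorname{dist}(PX,\ \mathbb E[PX|S]+U)^2\big]\le D'$;

(b) for $u\in U$, we have $P\Sigma^{1/2}\xi(u)=u$, and $\Sigma^{1/2}\xi(u)$ vanishes in every coordinate of $X$ that is determined by $S$.

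*Proof.* Let $\bar\Sigma\triangleq\mathbb E[\operatorname{Cov}(X|S)]$. Since $\bar\Sigma\preceq\Sigma$, we can write $\bar\Sigma^{1/2}=\Sigma^{1/2}T$ with $\|T\|\le1$. Let $U$ be spanned by the eigenvectors of $P\bar\Sigma P$ with eigenvalue at least $1$. The left-hand side of (a) is the sum of the other eigenvalues, which proves (a).

For $u\in U$, let $u^\circ\in U$ solve $P\bar\Sigma Pu^\circ=u$, and set $\xi(u)\triangleq T\bar\Sigma^{1/2}u^\circ$. Then $\|\xi(u)\|^2\le\langle u^\circ,u\rangle\le\|u\|^2$, and $\Sigma^{1/2}\xi(u)=\bar\Sigma u^\circ$. The rows of $\bar\Sigma$ for coordinates determined by $S$ are zero, which proves (b). ∎

**Lemma 8.** Let $X$ take values in $\llbracket0,A-1\rrbracket^D$, let $S$ be a finitely supported random variable, and let $U\subset\mathbb R^D$ be a subspace of dimension $k$. If $\mathbb E[\operatorname{dist}(X,x(S)+U)^2]\le4D$ for some function $x(\cdot)$, then $H(X|S)\le k\log A+5D$.

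*Proof.* Add to $X$ an independent uniform vector in $[0,1)^D$, and call the sum $\widetilde X$. Its differential entropy given $S$ equals $H(X|S)$. The projection of $\widetilde X$ onto $U$ has second moment at most $DA^2$. The projection of $\widetilde X-x(S)$ onto $U^\perp$ has second moment at most $9D$. By subadditivity and the Gaussian bound on differential entropy,

$$H(X|S)\le\frac k2\log\frac{2\pi\mathrm eDA^2}k+\frac{D-k}2\log\frac{18\pi\mathrm eD}{D-k},$$

where a term with a zero prefactor is omitted. This is at most

$$k\log A+\frac D2\big(\log(18\pi\mathrm e)+H_b(k/D)\big)\le k\log A+5D.\qquad∎$$
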